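\documentclass[10pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem*{convention}{Convention}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddc}{dd^c}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}

\title{A sharp Alexandrov type inequality on K\"ahler manifolds\\ and the isodiametric problem}
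\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ and diameter $D$, with holomorphic sectional curvature at least $\kappa$. We prove that the pseudoeffective threshold of the diagonal in $X\times X$ is at most the area of a doubled disc of curvature $\kappa$ and radius $D/2$. The bound is optimal for all $n,\kappa$ and $D$. For $X=\CP^1$ and $\kappa=0$ it is Alexandrov's area-diameter inequality, recently proved by Tseng. We deduce volume-diameter inequalities on Hermitian symmetric spaces and toric manifolds, determine the case of equality on $\CP^n$, and solve the K\"ahler isodiametric problem on $(\CP^1)^n$ for every $\kappa\geq0$. In particular, on a compact simply connected K\"ahler manifold of nonnegative sectional curvature, Bishop's volume bound can be divided by $2^n$.
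\end{abstract}

{\footnotesize \tableofcontents}

\section{Introduction}

Let $(N^m,g)$ be a closed Riemannian manifold with volume $V$ and diameter $D$. The isodiametric problem asks for the best upper bound of $V$ in terms of $D$ and a lower curvature bound. When $\mathrm{Ric}\geq0$, Bishop's theorem gives
\begin{equation}\label{eq:Bishop}
V\leq|\BB^m|D^m,
\end{equation}
where $\BB^m$ is the Euclidean unit ball. This estimate only sees the distances from one point. Nevertheless, by Rogers' lattice coverings \cite{Rogers}, there are flat tori which attain it up to a factor $e^{o(m)}$. An exponential improvement of \eqref{eq:Bishop} must therefore take the topology into account.

The model for such an improvement is a conjecture of Alexandrov \cite[p.~417]{Alexandrov}: a closed convex surface has area at most $\frac{\pi}{2}D^2$, the area of a doubled flat disc of radius $D/2$. Weaker constants were obtained by Calabi-Cao \cite{CalabiCao}, Shioya \cite{Shioya} and Stehl\'ik \cite{Stehlik}. The conjecture was proved in a recent preprint of Tseng \cite{Tseng}, by a two-point maximum argument for the Green function. Lai-Sun \cite{LaiSun} gave a proof by coupled random walks, which allows any lower curvature bound. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$, and let
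$$A_\kappa(t)=2\pi\int_0^t\sn s\ud s$$
be the area of a disc of radius $t$ in the plane of curvature $\kappa$.

\begin{theoremletter}[Tseng, Lai-Sun]\label{thm:A}
A Riemannian $2$-sphere with Gauss curvature at least $\kappa$ and diameter $D$ has area at most $2A_\kappa(D/2)$.
\end{theoremletter}

Lai-Sun ask how far \eqref{eq:Bishop} can be improved in general, and how the best constant depends on the manifold. Their explicit improvements concern oriented surfaces and nonflat hyperk\"ahler $4$-manifolds, where in the latter case they gain a factor $2$; see \cite[Theorem 1.3]{LaiSun}.

In this paper we extend Theorem \ref{thm:A} to K\"ahler manifolds of every dimension. The only curvature hypothesis is a lower bound for the holomorphic sectional curvature $H(v)=\sec(v,Jv)$. Several comparison theorems are known under this hypothesis. If $H\geq\kappa>0$, then $D\leq\pi/\sqrt\kappa$ by Tsukamoto \cite{Tsukamoto}, and Datar-Seshadri \cite{DS} recently proved that the volume is at most that of the Fubini-Study metric with $H\equiv\kappa$. For $H\geq0$, Liu \cite{Liu} proved a three circle theorem, which bounds the vanishing order of a holomorphic function at a point. We shall bound vanishing orders along the diagonal of $X\times X$.

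\begin{convention}
In what follows, $(X,g,J)$ is a compact connected K\"ahler manifold of complex dimension $n$, with K\"ahler form $\omega=g(J\cdot,\cdot)$, distance $d$, diameter $D$ and volume $V=\int_X\omega^n/n!$. We write $\ddc=\frac{i}{2\pi}\partial\bar\partial$, denote by $\Omega$ the product K\"ahler form on $X\times X$, and put
$$R=D/2,\qquad \fA=2A_\kappa(R).$$
\end{convention}

Recall that a function $\Psi\not\equiv-\infty$ on $X\times X$ is $\Omega$-psh if $\Psi+\varrho$ is plurisubharmonic whenever $\varrho$ is a local smooth function with $\ddc\varrho=\Omega$. The \emph{pseudoeffective threshold of the diagonal} is
\begin{equation}\label{eq:tau}
\tau(X,\omega)=\sup\big\{a\geq0:\ \Psi\leq a\log d^2+C\ \text{ for some $\Omega$-psh $\Psi$ and some } C\in\RR\big\}.
\end{equation}
It depends only on the complex manifold $X$ and the class $[\omega]$. Our first main theorem compares it with the diameter.

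\begin{theorem}\label{thm:threshold}
If $H\geq\kappa$, then
\begin{equation}\label{eq:main}
\tau(X,\omega)\leq2A_\kappa(D/2).
\end{equation}
The bound is optimal for every $n\geq1$, $\kappa\in\RR$ and $D>0$, where $D\leq\pi/\sqrt\kappa$ if $\kappa>0$.
\end{theorem}

On $\CP^1$ the threshold is at least the area, so \eqref{eq:main} contains Theorem \ref{thm:A}. For the second main theorem we need one more notation. The K\"ovner-Besicovitch measure of symmetry of a convex body $P\subset\RR^n$ is
$$\beta(P)=\max_{c\in\RR^n}\frac{\vol\big(P\cap(c-P)\big)}{\vol(P)}.$$
No symmetry is imposed on the metric in the following statement.

\begin{theorem}\label{thm:volume}
Assume that $H\geq\kappa$.
\begin{enumerate}[(1)]
\item If $X$ is biholomorphic to a Hermitian symmetric space of compact type, then
\begin{equation}\label{eq:vol-sym}
V\leq\frac{\fA^n}{n!}.
\end{equation}
For $X=\CP^n$, equality holds if and only if $\kappa>0$ and $g$ is a Fubini-Study metric with $H\equiv\kappa$.
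\item If $X$ is a projective toric manifold and $P$ is the moment polytope of $[\omega]$, then
\begin{equation}\label{eq:vol-toric}
V\leq\frac{\fA^n}{n!\,\beta(P)}.
\end{equation}
\item If $X=(\CP^1)^n$, then
\begin{equation}\label{eq:vol-product}
V\leq(\fA/n)^n.
\end{equation}
For every $\kappa\geq0$ and every $D$ as in Theorem \ref{thm:threshold}, the right side is the supremum of the volumes of all K\"ahler metrics on $(\CP^1)^n$ with $H\geq\kappa$ and diameter $D$.
\end{enumerate}
\end{theorem}

The metrics in (3) need not be products, since $H>0$ is an open condition. The supremum is approached by smoothing a product of $n$ equal doubled discs.

We give two applications. The first is an exponential improvement of \eqref{eq:Bishop}, which reduces to Alexandrov's inequality when $n=1$.

\begin{corollary}\label{cor:Bishop}
If $X$ is simply connected and has nonnegative sectional curvature, or more generally nonnegative holomorphic bisectional curvature, then
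$$V\leq2^{-n}|\BB^{2n}|D^{2n}.$$
Moreover, there is an absolute constant $c>0$ such that every K\"ahler metric with $H\geq0$ on a projective toric manifold satisfies $V\leq e^{-cn}|\BB^{2n}|D^{2n}$.
\end{corollary}

The second shows that on $\CP^n$ the deficit in Tsukamoto's diameter bound is controlled linearly by the volume deficit.

\begin{corollary}\label{cor:diameter}
Let $g$ be a K\"ahler metric on $\CP^n$ with $H\geq4$, and let $V_{\FS}=\pi^n/n!$. Then
$$V\leq(1-\cos D)^nV_{\FS}\qquad\text{and}\qquad\frac\pi2\Big(\frac{V}{V_{\FS}}\Big)^{1/n}\leq D\leq\frac\pi2.$$
\end{corollary}

Two limitations should be stated. First, we do not solve the isodiametric problem under a lower Ricci bound alone. Second, we do not know whether \eqref{eq:vol-sym} is optimal on $\CP^n$ when $n\geq2$ and $\kappa=0$. In that case the supremum of $(n!V)^{1/n}/D^2$ lies between the Fubini-Study value $4/\pi$ and our bound $\pi/2$.

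The two-point maximum argument is due to Tseng, and the midpoint support function in Lemma \ref{lem:support} is taken from \cite[(2.9)]{LaiSun}. Their identity for the mixed Hessian of the Green function is not available on a general K\"ahler manifold. We replace it by plurisubharmonicity, which can be tested on a single complex line, and this is why only $H$ appears. In the one-point setting the same observation underlies \cite{Liu}. The geometry of the diagonal was used in the opposite direction by Hwang-To \cite{HwangTo}, to bound the gonality of a hyperbolic surface from below by its injectivity radius.

In Section \ref{sec:diagonal} we construct functions with a logarithmic pole along the diagonal and obtain lower bounds for $\tau$. Theorem \ref{thm:threshold} is proved in Section \ref{sec:comparison}. Section \ref{sec:volume} contains the proofs of Theorem \ref{thm:volume} and Corollaries \ref{cor:Bishop}-\ref{cor:diameter}.

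\section{Logarithmic poles along the diagonal}\label{sec:diagonal}

No curvature assumption is made in this section. Any two distance functions on $X$ are comparable, so the $\partial\bar\partial$-lemma shows that $\tau$ depends only on $[\omega]$. The following properties are immediate from \eqref{eq:tau}.
\begin{enumerate}[(a)]
\item $\tau(X,\lambda\omega)=\lambda\tau(X,\omega)$ for $\lambda>0$.
\item $\tau(X,\omega+\omega')\geq\tau(X,\omega)$ for any K\"ahler form $\omega'$.
\item $\tau(X_1\times X_2,\omega_1+\omega_2)\geq\tau(X_1,\omega_1)+\tau(X_2,\omega_2)$.
\end{enumerate}
For (c), add two admissible functions and note that the distance in each factor is at most the distance in the product.

\subsection{Projective spaces}

Let $\omega_{\FS}=\ddc\log|x|^2$ in homogeneous coordinates, so that a line has area one. Any K\"ahler form on $\CP^n$ can be written as
$$\omega=a\,\omega_{\FS}+\ddc\varphi,\qquad a>0,\quad\varphi\in C^\infty(\CP^n),$$
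and then $V=a^n/n!$. Define
\begin{equation}\label{eq:Psi0}
\Psi_0(x,y)=a\log\frac{|x\wedge y|^2}{|x|^2|y|^2}-\varphi(x)-\varphi(y).
\end{equation}
Then $\Psi_0=a\log d^2+O(1)$ and
\begin{equation}\label{eq:ddcPsi0}
\Omega+\ddc\Psi_0=a\,\ddc\log|x\wedge y|^2\geq0.
\end{equation}
Hence
\begin{equation}\label{eq:tau-CPn}
\tau(\CP^n,\omega)\geq a.
\end{equation}

\subsection{Symmetric spaces and toric manifolds}

\begin{lemma}\label{lem:sections}
Let $[\omega]=c_1(L)$. If a nonzero section $S\in H^0(X,L^k)\otimes H^0(X,L^k)$ vanishes to order at least $m$ on a dense subset of the diagonal, then $\tau(X,\omega)\geq m/k$.
\end{lemma}

\begin{proof}
The set where $S$ vanishes to order at least $m$ is closed, so it contains the diagonal. Give $L$ a Hermitian metric with Chern form $\omega$. By Taylor's formula and compactness, $|S|\leq Cd^m$. Thus the $\Omega$-psh function $\frac1k\log|S|^2$ is at most $\frac mk\log d^2+C$.
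\end{proof}

\begin{lemma}\label{lem:lower}
If $X$ is biholomorphic to a Hermitian symmetric space of compact type, then $\tau(X,\omega)^n\geq n!\,V$. If $X$ is a projective toric manifold with moment polytope $P$, then $\tau(X,\omega)^n\geq n!\,\beta(P)V$.
\end{lemma}

\begin{proof}
In both cases $H^{2,0}(X)=0$, so rational classes are dense in the K\"ahler cone. The quantities $V$ and $\beta(P)$ are continuous in the class. Approximating $(1-\ve)[\omega]$ by rational classes and using (a) and (b), we may assume that $[\omega]=c_1(L)$ with $L$ ample.

Vanishing to order $m$ at a point imposes $\binom{m+n-1}{n}=m^n/n!+O(m^{n-1})$ linear conditions. Therefore, if $\mathcal P_k$ are spaces of holomorphic functions near a point with $\dim\mathcal P_k=vk^n+o(k^n)$ and $v>0$, there are nonzero $s_k\in\mathcal P_k$ which vanish there to order at least $m_k$, where
\begin{equation}\label{eq:count}
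m_k/k\to(n!\,v)^{1/n}.
\end{equation}

Suppose that $X$ is Hermitian symmetric. We use Harish-Chandra coordinates \cite[Ch.~VIII, \S7]{Helgason}. They give a Zariski open cell $\CC^n\subset X$ such that the translations and the map $z\mapsto-z$ extend to elements of the identity component of $\mathrm{Aut}(X)$. These automorphisms preserve the isomorphism class of $L$. The bundle $L$ has an algebraic trivialization over $\CC^n$, unique up to a constant factor. Hence $H^0(X,L^k)$ is identified with a space $\mathcal P_k$ of polynomials which is invariant under translations and under $z\mapsto-z$. Its dimension is $Vk^n+o(k^n)$.

Choose $s_k$ as in \eqref{eq:count} at the origin, and set
$$S_k(x,y)=s_k(x-y).$$
This polynomial belongs to $\mathcal P_k$ in each variable when the other is fixed, so $S_k\in\mathcal P_k\otimes\mathcal P_k$. It vanishes to order at least $m_k$ on the diagonal of $\CC^n\times\CC^n$. Lemma \ref{lem:sections} gives $\tau\geq(n!V)^{1/n}$.

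Suppose that $X$ is toric. Then $P$ is a lattice polytope with $\vol(P)=V$, and the monomials $z^\alpha$, $\alpha\in kP\cap\ZZ^n$, form a basis of $H^0(X,L^k)$ on the open orbit $(\CC^*)^n$; see \cite{Fulton}. Take $c\in\mathbb Q^n$ such that $Q=P\cap(c-P)$ has interior points, and consider those $k$ with $kc\in\ZZ^n$. Let $\mathcal P_k$ be the span of the $z^\alpha$ with $\alpha\in kQ\cap\ZZ^n$. Choose $s_k=\sum b_\alpha z^\alpha$ as in \eqref{eq:count} at the point $(1,\dots,1)$, with $v=\vol(Q)$. Both $\alpha$ and $kc-\alpha$ lie in $kP$, so
$$S_k(x,y)=y^{kc}s_k(x/y)=\sum_\alpha b_\alpha x^\alpha y^{kc-\alpha}$$
belongs to $H^0(X,L^k)\otimes H^0(X,L^k)$. It vanishes to order at least $m_k$ on the diagonal of the open orbit. Lemma \ref{lem:sections} gives $\tau^n\geq n!\vol(Q)$, and we take the supremum over $c$.
\end{proof}

\section{The Alexandrov type inequality}\label{sec:comparison}

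From now on we assume $H\geq\kappa$. By Tsukamoto's bound, $\sn>0$ on an open interval containing $(0,R]$. We shall use the formula
\begin{equation}\label{eq:ddc-Hess}
4\pi\,\ddc u(W,JW)=\nabla^2u(W,W)+\nabla^2u(JW,JW),
\end{equation}
which holds for $C^2$ functions on any K\"ahler manifold.

\subsection{Two-point comparison}

By a \emph{segment} we mean a unit speed minimizing geodesic $\gamma:[-t,t]\to X$ with $0<t\leq R$. Its pair of endpoints and its outward direction are
$$\mathsf p_\gamma=\big(\gamma(-t),\gamma(t)\big)\in X\times X,\qquad W_\gamma=\big(-\gamma'(-t),\gamma'(t)\big).$$
Note that $\Omega(W_\gamma,JW_\gamma)=2$. We also introduce
$$\rho_\gamma(x,y)=\frac12\big(d(\gamma(0),x)+d(\gamma(0),y)\big)$$
and the curvature excess
\begin{equation}\label{eq:excess}
\cD(\gamma)=\frac{1}{2\sn^2t}\int_{-t}^t\big(H(\gamma'(s))-\kappa\big)\sn^2s\ud s\geq0.
\end{equation}
By the triangle inequality $\rho_\gamma\geq d/2$, and both sides equal $t$ at $\mathsf p_\gamma$.

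\begin{lemma}\label{lem:support}
The function $\rho_\gamma$ is smooth near $\mathsf p_\gamma$. If $f$ is $C^2$ near $t$ and $f'(t)\geq0$, then
$$4\pi\,\ddc(f\circ\rho_\gamma)(W_\gamma,JW_\gamma)\leq f''(t)+\Big(\frac{\sn't}{\sn t}-\cD(\gamma)\Big)f'(t).$$
\end{lemma}

\begin{proof}
Let $r=d(\gamma(0),\cdot)$. Since $\gamma(0)$ is an interior point of a minimizing geodesic, it is not a cut point of either endpoint. The cut relation is symmetric, so $r$ is smooth near $\gamma(\pm t)$. The two components of $W=W_\gamma$ are the values of $\nabla r$ at these points. Thus
\begin{equation}\label{eq:first-order}
d\rho_\gamma(W)=1,\qquad d\rho_\gamma(JW)=0,\qquad\nabla^2\rho_\gamma(W,W)=0.
\end{equation}
The field $J\gamma'$ is parallel and normal to $\gamma$. Applying the index lemma on $[0,t]$ to $\frac{\sn s}{\sn t}J\gamma'(s)$, we get
\begin{align*}
\nabla^2r\big(J\gamma'(t),J\gamma'(t)\big)
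&\leq\frac1{\sn^2t}\int_0^t\big((\sn's)^2-H(\gamma'(s))\sn^2s\big)\ud s\\
&=\frac{\sn't}{\sn t}-\frac1{\sn^2t}\int_0^t\big(H(\gamma'(s))-\kappa\big)\sn^2s\ud s.
\end{align*}
The same estimate holds on $[-t,0]$. The average of the two is
$$\nabla^2\rho_\gamma(JW,JW)\leq\frac{\sn't}{\sn t}-\cD(\gamma).$$
The lemma now follows from \eqref{eq:ddc-Hess}, \eqref{eq:first-order} and the chain rule.
\end{proof}

The comparison functions are radial potentials on the model disc of radius $R$. Let $q\geq0$ be continuous on $[0,\infty)$, and let $b$ be a number with
\begin{equation}\label{eq:mass}
2\pi\int_0^Rq(s)\sn s\ud s<b.
\end{equation}
Let $f$ be a primitive of
\begin{equation}\label{eq:f}
f'(t)=\frac2{\sn t}\Big(b-2\pi\int_0^tq(s)\sn s\ud s\Big).
\end{equation}
Then $f$ is $C^2$ and $f'>0$ on an open interval containing $(0,R]$. Moreover,
\begin{equation}\label{eq:f-ODE}
f''+\frac{\sn'}{\sn}f'=-4\pi q,\qquad f(t)=b\log t^2+O(1)\quad\text{as } t\to0.
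\end{equation}

\begin{lemma}\label{lem:touch}
Let $q,b,f$ be as above. Let $\Psi:X\times X\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$, with $\Psi\leq a\log d^2+C$ for some $a>b$. Then there is a segment $\gamma:[-t,t]\to X$ such that $\Psi-f\circ\rho_\gamma$ has a finite local maximum at $\mathsf p_\gamma$, and
\begin{equation}\label{eq:touch}
\big(\Omega+\ddc(f\circ\rho_\gamma)\big)(W_\gamma,JW_\gamma)\leq2-q(t)-\frac{f'(t)}{4\pi}\cD(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi-f(d/2)$ is upper semicontinuous off the diagonal. Since $a>b$, it tends to $-\infty$ uniformly as $d\to0$. Hence it attains a finite maximum at a pair of distinct points. Let $\gamma$ be a segment joining them. As $f$ is increasing, we have $f\circ\rho_\gamma\geq f(d/2)$ near $\mathsf p_\gamma$, with equality at $\mathsf p_\gamma$. So $\mathsf p_\gamma$ is a local maximum point of $\Psi-f\circ\rho_\gamma$. Inequality \eqref{eq:touch} follows from Lemma \ref{lem:support} and \eqref{eq:f-ODE}.
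\end{proof}

\begin{proof}[Proof of \eqref{eq:main} in Theorem \ref{thm:threshold}]
Suppose that $\tau>\fA$. Then there are $a>2A_\kappa(R)$ and an $\Omega$-psh function $\Psi\leq a\log d^2+C$. Choose constants $q>2$ and $b$ with $qA_\kappa(R)<b<a$, and let $\gamma$ be given by Lemma \ref{lem:touch}.

Write $\Omega=\ddc\varrho$ near $\mathsf p_\gamma$. After adding a constant to $f$, the $C^2$ function $u=\varrho+f\circ\rho_\gamma$ lies above the plurisubharmonic function $\varrho+\Psi$ and agrees with it at $\mathsf p_\gamma$. Restrict both functions to a holomorphic disc centered at $\mathsf p_\gamma$ and tangent to $W_\gamma$. The sub-mean value inequality for $\varrho+\Psi$ shows that $u(\mathsf p_\gamma)$ is at most the mean of $u$ over every small circle about the center. Therefore $\ddc u(W_\gamma,JW_\gamma)\geq0$. On the other hand, \eqref{eq:touch} gives $\ddc u(W_\gamma,JW_\gamma)\leq2-q<0$, a contradiction.
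\end{proof}

\subsection{Products of doubled discs}

\begin{lemma}\label{lem:example}
Let $\kappa\in\RR$, $\ve>0$ and $D>0$, with $D\leq\pi/\sqrt\kappa$ if $\kappa>0$. There is a smooth metric on $\CP^1$ with Gauss curvature at least $\kappa$, diameter $D$ and area at least $2A_\kappa(D/2)-\ve$.
\end{lemma}

\begin{proof}
If $\kappa>0$ and $D=\pi/\sqrt\kappa$, take the round sphere. Otherwise $\sn'R>0$. For $0<\delta<R$, let $\chi\geq0$ be a smooth bump function which is even about $R$, positive at $R$ and supported in $(R-\delta,R+\delta)$. For $\lambda\geq0$ solve
$$h''+(\kappa+\lambda\chi)h=0,\qquad h(0)=0,\quad h'(0)=1.$$
By Sturm comparison there is a least $\lambda_1>0$ for which $h$ has a zero in $(0,R]$. This zero is $R$, and $h'(R)<0$ there. Hence for some $\lambda\in(0,\lambda_1)$ we have $h>0$ on $(0,R]$ and $h'(R)=0$. This $h$ is even about $R$.

Thus $\mathrm dr^2+h(r)^2\mathrm d\theta^2$, $0\leq r\leq D$, is a smooth metric on the sphere with curvature $\kappa+\lambda\chi$. Its poles are at distance $D$. Two points with coordinates $r,r'$ are joined through a pole by a path of length $\min\{r+r',2D-r-r'\}\leq D$. The area is at least $2A_\kappa(R-\delta)$, and we take $\delta$ small.
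\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{thm:threshold}]
For a unit vector $v=(v_i)$ in a K\"ahler product we have $H(v)=\sum_i|v_i|^4H_i(v_i)$.

Let $\kappa\geq0$. Apply Lemma \ref{lem:example} with $n\kappa$ and $D/\sqrt n$ in place of $\kappa$ and $D$. Since $2A_{n\kappa}(R/\sqrt n)=\fA/n$, we get a sphere $\Sigma$ of area at least $\fA/n-\ve$. The product $\Sigma^n$ has diameter $D$ and $H\geq n\kappa\sum_i|v_i|^4\geq\kappa$. By (c) and \eqref{eq:tau-CPn},
\begin{equation}\label{eq:product-example}
\tau(\Sigma^n)\geq\fA-n\ve,\qquad\mathrm{Vol}(\Sigma^n)\geq(\fA/n-\ve)^n.
\end{equation}

Let $\kappa<0$. For $n=1$ use Lemma \ref{lem:example} itself. For $n\geq2$, take the product of a sphere from that lemma, of diameter $\sqrt{D^2-\ve^2}$, with a Fubini-Study $\CP^{n-1}$ of diameter $\ve$. It has $H\geq\kappa$ and diameter $D$, and $\tau\geq\fA-o(1)$ as $\ve\to0$.
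\end{proof}

\section{The volume-diameter inequality}\label{sec:volume}

The inequalities in Theorem \ref{thm:volume} follow at once from the previous two sections. For the case of equality we perturb the function $\Psi_0$ of \eqref{eq:Psi0}, and we prepare this perturbation first.

Let $X=\CP^n$ and $\omega=a\,\omega_{\FS}+\ddc\varphi$. Let $\mathrm{Gr}$ be the Grassmannian of lines in $X$, and let $\ell(x,y)\in\mathrm{Gr}$ be the line through two distinct points. Equip $\mathrm{Gr}$ with $a$ times the Fubini-Study form of its Pl\"ucker embedding. Off the diagonal, \eqref{eq:ddcPsi0} then reads
\begin{equation}\label{eq:Grassmann}
(\Omega+\ddc\Psi_0)(W,JW)=|\ell_*W|^2.
\end{equation}
Let $F=\{(x,l):x\in l\}\subset X\times\mathrm{Gr}$, with projections $\pi_1:F\to X$ and $\pi_2:F\to\mathrm{Gr}$. Define a smooth function on $F$ by
$$\eta(x,l)=\log\frac{|v|_g^2}{|v|_{\FS}^2}+\frac2a\varphi(x),\qquad0\neq v\in T_xl.$$

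\begin{lemma}\label{lem:eta}
Suppose that $\kappa a<4\pi$, and put $3\mu=\frac2a-\frac{\kappa}{2\pi}>0$. There is a constant $C_0>0$ such that every $Z\in TF$ with $|\pi_{1*}Z|=1$ satisfies
$$\ddc\eta(Z,JZ)+C_0|\pi_{2*}Z|^2\geq2\mu-\frac{H(\pi_{1*}Z)-\kappa}{2\pi}.$$
\end{lemma}

\begin{proof}
The map $\pi_1$ identifies the fiber $\pi_2^{-1}(l)$ with the line $l$. Let $K_l$ be the Gauss curvature of the metric induced by $g$ on $l$. For a local nonvanishing holomorphic vector field $v$ on $l$,
$$-\ddc\log|v|_g^2=\frac{K_l}{2\pi}\,\omega,\qquad-\ddc\log|v|^2_{\FS}=2\,\omega_{\FS}.$$
Hence $\ddc\eta=\big(\frac2a-\frac{K_l}{2\pi}\big)\omega$ on the fiber. Since $l$ is a complex curve, the Gauss equation gives $K_l\leq H(v)$. It follows that the continuous function
$$\Theta(Z)=\ddc\eta(Z,JZ)+\frac{H(\pi_{1*}Z)-\kappa}{2\pi},\qquad|\pi_{1*}Z|=1,$$
is at least $3\mu$ wherever $\pi_{2*}Z=0$.

The set $\{|\pi_{1*}Z|=1,\ |\pi_{2*}Z|\leq1\}$ is compact. So there is $\sigma>0$ such that $\Theta(Z)\geq2\mu$ for $|\pi_{2*}Z|\leq\sigma$. For $|\pi_{2*}Z|\geq\sigma$ we use the bound $\Theta(Z)\geq-C(1+|\pi_{2*}Z|^2)$ and take $C_0$ large.
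\end{proof}

\begin{lemma}\label{lem:strict}
Let $X=\CP^n$ and $H\geq\kappa$. If $a=\fA$, then $\kappa a\geq4\pi$.
\end{lemma}

\begin{proof}
Suppose that $a=\fA$ and $\kappa a<4\pi$. Let $\mu$ and $C_0$ be as in Lemma \ref{lem:eta}, and let $0<\ve\leq\min\{1/(2C_0),2/\mu\}$. For $x\neq y$ set
$$\Psi_\ve(x,y)=\Psi_0(x,y)+\ve\,\eta\big(x,\ell(x,y)\big)+\ve\,\eta\big(y,\ell(x,y)\big),$$
and put $\Psi_\ve=-\infty$ on the diagonal. This function is smooth off the diagonal, and $\Psi_\ve=a\log d^2+O(1)$ because $\eta$ is bounded.

For a segment $\gamma:[-t,t]\to X$ write $h_\pm=H(\gamma'(\pm t))-\kappa$. The maps $(x,y)\mapsto(x,\ell(x,y))$ and $(x,y)\mapsto(y,\ell(x,y))$ are holomorphic. Each sends $W_\gamma$ to a vector $Z$ with $|\pi_{1*}Z|=1$ and $\pi_{2*}Z=\ell_*W_\gamma$. Since $2C_0\ve\leq1$, Lemma \ref{lem:eta} and \eqref{eq:Grassmann} give
\begin{equation}\label{eq:perturbed}
(\Omega+\ddc\Psi_\ve)(W_\gamma,JW_\gamma)\geq\ve\Big(4\mu-\frac{h_-+h_+}{2\pi}\Big).
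\end{equation}

Next we choose the comparison function. Let $\Lambda=1+\max(H-\kappa)/\pi$, so that $(h_-+h_+)/2\pi\leq\Lambda$. Take a continuous function $q_0$ with $-\mu\leq q_0\leq\Lambda$ and
$$q_0=-\mu\ \text{ on }[0,R-2\delta],\qquad q_0=\Lambda\ \text{ on }[R-\delta,\infty).$$
Here $\delta>0$ is fixed, independently of $\ve$, so small that $\int_0^Rq_0(s)\sn s\ud s<0$. Then $q=2+\ve q_0$ is nonnegative and $2\pi\int_0^Rq(s)\sn s\ud s<\fA=a$. So we may choose $b<a$ satisfying \eqref{eq:mass}, and define $f$ by \eqref{eq:f}.

Let $\gamma$ be the segment which Lemma \ref{lem:touch} provides for $\Psi_\ve$. At the local maximum point $\mathsf p_\gamma$ we have $\ddc\Psi_\ve\leq\ddc(f\circ\rho_\gamma)$. Comparing \eqref{eq:touch} with \eqref{eq:perturbed}, we find
\begin{equation}\label{eq:contradiction}
\ve\Big(4\mu+q_0(t)-\frac{h_-+h_+}{2\pi}\Big)+\frac{f'(t)}{4\pi}\cD(\gamma)\leq0.
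\end{equation}
The last term is nonnegative, so the bracket is nonpositive. This excludes $q_0(t)=\Lambda$, and we conclude that
\begin{equation}\label{eq:three}
t<R-\delta,\qquad\max\{h_-,h_+\}\geq3\pi\mu,\qquad f'(t)\cD(\gamma)\leq4\pi\Lambda\ve.
\end{equation}

Finally we bound $f'(t)\cD(\gamma)$ from below. The positive constants $c_1,c_2,\theta$ below do not depend on $\ve$. Note that $\sn s$ is comparable to $s$ on $[0,R]$. By \eqref{eq:mass}, \eqref{eq:f} and the first inequality in \eqref{eq:three},
$$f'(t)\geq\frac{4\pi}{\sn t}\int_t^Rq(s)\sn s\ud s\geq\frac{8\pi}{\sn t}\int_{R-\delta}^R\sn s\ud s\geq\frac{c_1}{t}.$$
Reversing $\gamma$ if necessary, we may assume $h_+\geq3\pi\mu$. Along unit speed geodesics, $H(\gamma'(s))$ is uniformly Lipschitz in $s$. Hence there is $\theta\in(0,1)$ such that $H(\gamma'(s))-\kappa\geq\pi\mu$ for $(1-\theta)t\leq s\leq t$. By \eqref{eq:excess}, $\cD(\gamma)\geq c_2t$. The last inequality in \eqref{eq:three} now gives $c_1c_2\leq4\pi\Lambda\ve$, which is false for small $\ve$.
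\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Inequalities \eqref{eq:vol-sym} and \eqref{eq:vol-toric} follow from Lemma \ref{lem:lower} and \eqref{eq:main}.

Let $X=(\CP^1)^n$, and let $a_i$ be the integral of $\omega$ over the $i$-th factor. Then $\omega$ is cohomologous to a product form, and $V=a_1\cdots a_n$. By (c), \eqref{eq:tau-CPn} and \eqref{eq:main},
$$nV^{1/n}\leq a_1+\dots+a_n\leq\tau(X,\omega)\leq\fA.$$
This is \eqref{eq:vol-product}. Its optimality for $\kappa\geq0$ is shown by \eqref{eq:product-example}.

It remains to treat equality in \eqref{eq:vol-sym} on $\CP^n$, which means $a=\fA$. Lemma \ref{lem:strict} then gives $\kappa\geq4\pi/a>0$. By Berger's formula \cite{Berger}, the scalar curvature $S$ at a point is $n(n+1)$ times the average of $H$ over the unit sphere at that point. On the other hand,
$$\int_XS\ud\mu_g=\frac{4\pi}{(n-1)!}\,c_1(X)\cdot[\omega]^{n-1}=n(n+1)\frac{4\pi}{a}V.$$
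So the average of $H$ over the unit tangent bundle is $4\pi/a\leq\kappa$. This forces $H\equiv\kappa$, and $g$ is a Fubini-Study metric. Conversely, such a metric has $D=\pi/\sqrt\kappa$ and $a=4\pi/\kappa=\fA$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bishop}]
For $\kappa=0$ we have $\fA=\frac\pi2D^2$, and therefore
$$\frac{\fA^n}{n!}=2^{-n}|\BB^{2n}|D^{2n}.$$
A bisectional curvature is a nonnegative combination of two sectional curvatures, and nonnegative bisectional curvature implies $H\geq0$. By Mok's theorem \cite{Mok}, a compact simply connected K\"ahler manifold with nonnegative bisectional curvature is biholomorphic to a Hermitian symmetric space of compact type. The first assertion thus follows from \eqref{eq:vol-sym}.

For the second we use two results from convex geometry. Campos, van Hintum, Morris and Tiba \cite{CHMT} proved that every convex body $P\subset\RR^n$ satisfies $\beta(P)\geq2^{-n}\exp(c'n/L_P^2)$, where $L_P$ is its isotropic constant and $c'>0$ is absolute. Klartag-Lehec \cite{KL} proved that $L_P$ is bounded by an absolute constant. Hence $\beta(P)\geq2^{-n}e^{cn}$, and we apply \eqref{eq:vol-toric}.
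\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diameter}]
For $\kappa=4$ we have $D\leq\pi/2$ and $\fA=\pi(1-\cos D)$, so the first inequality is \eqref{eq:vol-sym}. The lower bound for $D$ follows since $1-\cos D\leq2D/\pi$ on $[0,\pi/2]$.
\end{proof}

\begin{remark}
Multiplying the lengths of the Fubini-Study metric with $H\equiv4$ by $\lambda\leq1$ gives $H\geq4$, $D=\lambda\pi/2$ and $V=\lambda^{2n}V_{\FS}$. So the linear dependence of the diameter deficit on the volume deficit in Corollary \ref{cor:diameter} has the optimal order.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alexandrov} A. D. Alexandrov, \emph{Die innere Geometrie der konvexen Fl\"achen}, Akademie-Verlag, Berlin, 1955.

\bibitem{Berger} M. Berger, \emph{Sur les vari\'et\'es d'Einstein compactes}, Comptes Rendus de la IIIe R\'eunion du Groupement des Math\'ematiciens d'Expression Latine (Namur, 1965), Louvain, 1966, 35--55.

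\bibitem{CalabiCao} E. Calabi and J. Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. \textbf{36} (1992), 517--549.

\bibitem{CHMT} M. Campos, P. van Hintum, R. Morris and M. Tiba, \emph{Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res. Not. IMRN (2024).

\bibitem{DS} V. Datar and H. Seshadri, \emph{Volume comparison and rigidity for positive holomorphic sectional curvature}, arXiv:2608.15850.

\bibitem{Fulton} W. Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud. 131, Princeton University Press, 1993.

\bibitem{Helgason} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{HwangTo} J.-M. Hwang and W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. \textbf{134} (2012), 259--283.

\bibitem{KL} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

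\bibitem{LaiSun} M. Lai and G. Sun, \emph{Isodiametric inequalities via coupled geodesic random walks}, arXiv:2612.45814.

\bibitem{Liu} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.

\bibitem{Mok} N. Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. \textbf{27} (1988), 179--214.

\bibitem{Rogers} C. A. Rogers, \emph{Lattice coverings of space}, Mathematika \textbf{6} (1959), 33--39.

\bibitem{Shioya} T. Shioya, \emph{Estimate of isodiametric constant for closed surfaces}, Geom. Dedicata \textbf{174} (2015), 279--285.

\bibitem{Stehlik} M. Stehl\'ik, \emph{An improved isodiametric inequality for convex surfaces}, arXiv:2611.08829.

\bibitem{Tseng} Tseng, preprint on Alexandrov's area-diameter conjecture, cited here through \cite{LaiSun}, where it is reference 15.

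\bibitem{Tsukamoto} Y. Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. \textbf{33} (1957), 333--335.

\end{thebibliography}
\end{document}
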